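\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{{\bar{\QQ}}}
\newcommand{\Kcal}{{\mathcal K}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Pcal}{{\mathcal P}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\epsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

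\title[Height Estimates on Semiabelian Schemes]
{Height Estimates and the Bounded Height Conjecture for Semiabelian Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\to S$ be a family of semiabelian varieties over a base of any
dimension, and let $X\subset G$ be a subvariety. We prove a lower bound
for the height of a point of~$X$ modulo an algebraic subgroup, with
constants and an exceptional set that do not depend on the subgroup. This
establishes the bounded height conjecture for semiabelian schemes. It
covers all flat subgroup schemes, and also the subgroups of single fibers
that appear when the extension class degenerates. The bounded height
theorems of Habegger, K\"uhne and Ge are special cases, and the proof does
not use them. We deduce a specialization theorem over bases whose dimension
may be as large as that of the fibers.
\end{abstract}

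\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

Away from a proper closed subset, a generically finite map cannot shrink
heights by more than a constant factor. Precisely, Silverman~\cite{Sil11}
showed that a dominant rational map $\f:W\dashrightarrow V$ with
$\dim W=\dim V$ satisfies
\begin{equation}
  \label{eqn:sil}
  h_V\bigl(\f(P)\bigr)\ge C_1h_W(P)-C_2
\end{equation}
on a nonempty Zariski open set. When $V$ is semiabelian, it follows that the
points of this open set with torsion image have bounded height.

A specialization theorem for several sections needs~\eqref{eqn:sil} for
infinitely many maps at once, namely the quotient maps by algebraic
subgroups, with the same constants and the same open set. This can fail. The
line $\{2\}\times\GG_m$ meets the subgroups $x_2=x_1^n$ in the points
$(2,2^n)$, whose heights are unbounded. We show that in any family of
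semiabelian varieties such failures are confined to a geometrically defined
locus.

Fix an embedding $\Qbar\subset\CC$. Let $S$ be a smooth irreducible
quasi-projective variety over~$\Qbar$, and let
\[
  1\longrightarrow\GG_m^r\longrightarrow G\longrightarrow A\longrightarrow0
\]
be an extension of a polarized abelian scheme $A/S$ of relative
dimension~$g$. We write $h$ for the Weil height attached to a projective
embedding, and $\hhat\ge0$ for the canonical height on the fibers~$G_s$; see
Section~\ref{section:heights}.

Near a complex point of~$G$, choose a splitting
$H_1(G_s,\ZZ)=H_1(A_s,\ZZ)\oplus\ZZ^r$ and a symplectic basis of
$H_1(A_s,\RR)$, both locally constant in~$s$. In suitable coordinates on
$\Lie G_s=\CC^g\oplus\CC^r$, the periods of $G_s$ and a logarithm of the
point $x\in G_s$ are the columns of
\begin{equation}
  \label{eqn:periods}
  \begin{pmatrix}\tau&1&0\\ \zeta&0&1\end{pmatrix}
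  \qquad\text{and}\qquad
  \begin{pmatrix}z\\u\end{pmatrix}.
\end{equation}
The entries are holomorphic functions of~$x$. On an irreducible algebraic
or analytic subvariety $Y\subset G_\CC$ they generate fields
\[
  F_0=\CC,\quad F_1=\CC(\tau),\quad F_2=F_1(z),\quad
  F_3=F_2(\zeta),\quad F_4=F_3(u),
\]
which do not depend on the choices made.

\begin{definition}
Put $d_i(Y)=\trdeg(F_i/F_{i-1})$ and $\delta(Y)=d_2(Y)+d_4(Y)$. For an
integer $t\ge0$, an irreducible algebraic subvariety $Y\subset G_\CC$ is
\emph{$t$-anomalous} if
\[
  \dim Y>\max\bigl\{0,\delta(Y)-t\bigr\}.
\]
An algebraic subgroup $H\subset G_s$ is \emph{admissible} if the image
in~$A_s$ of its identity component is the fiber of an abelian subscheme
of~$A$.
\end{definition}

If $Y$ lies in one fiber, then $\delta(Y)$ is the dimension of the smallest
coset containing~$Y$~\cite{Ax}, and we recover the anomalous subvarieties of
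Bombieri, Masser and Zannier~\cite{BMZ07}. If $r=0$, then $\delta(Y)$ is the
relative dimension of the weakly special closure of~$Y$, and we recover
Gao's degeneracy loci~\cite{Gao}. In general, cosets do not suffice to
describe the exceptional set; see Example~\ref{ex:ribet}.

The fibers of flat subgroup schemes are admissible. So are many subgroups
that exist only in special fibers, where the extension happens to split over
part of~$A_s$. If $A$ is constant, then every subgroup of every fiber is
admissible.

\begin{theorem}
\label{thm:main}
Let $X\subset G$ be a subvariety and $\psi$ a morphism from $X$ to a
projective space, both defined over~$\Qbar$, and let $t\ge0$. Let
$X^\circ\subset X(\CC)$ be the set of points that lie on no $t$-anomalous
subvariety of a fiber of~$\psi$. There are constants $C_1>0$ and $C_2$ such
that
\begin{equation}
  \label{eqn:main}
  \hhat(x-y)+h\bigl(\psi(x)\bigr)\ge C_1h(x)-C_2
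\end{equation}
whenever $s\in S(\Qbar)$, $x\in X^\circ\cap G_s(\Qbar)$, and
$y\in G_s(\Qbar)$ lies in an admissible subgroup of dimension at most~$t$.

If $X$ is irreducible and $X^\circ$ contains a smooth point of~$X$, then
such an estimate also holds with $X^\circ$ replaced by a nonempty Zariski
open subset of~$X$.
\end{theorem}

For $G=S$ this is~\eqref{eqn:sil}. Taking $\psi$ constant and $y=x$ gives
the bounded height conjecture for semiabelian schemes.

\begin{corollary}
\label{cor:bhc}
The points of $X(\Qbar)$ that lie in an admissible subgroup of dimension at
most~$t$, and on no $t$-anomalous subvariety of~$X$, form a set of bounded
height.
\end{corollary}

For a torus this statement was proved for curves in~\cite{BMZ99} and
conjectured in general in~\cite{BMZ07}. Habegger proved it for
tori~\cite{Hab1} and for abelian varieties~\cite{Hab2}, and
K\"uhne~\cite{Kuhne} proved it for a single semiabelian variety. For abelian
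schemes it is due to Ge~\cite{Ge}, who extended Silverman's specialization
theorem~\cite{Sil83} to bases of higher dimension; see~\cite{BCGT} for
consequences. Small points and torsion points in semiabelian families have
been studied recently in~\cite{HLY,ND}.

A proof of the Zilber--Pink conjecture for mixed Shimura varieties has just
been announced~\cite{OpenAI}. We have not seen it and do not use it. That
conjecture concerns subgroups of codimension greater than~$\dim X$. The main
case of Corollary~\ref{cor:bhc} is codimension equal to~$\dim X$, where the
intersection is typically Zariski dense and only its height can be bounded.

Theorem~\ref{thm:main} also shows how K\"uhne's bound varies with the
subvariety and with the extension class.

\begin{theorem}
\label{thm:uniform}
Suppose that $A$ is constant, and let $X\subset G$ be a subvariety
over~$\Qbar$. There is a constant $C$ such that
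\[
  h(x)\le C\bigl(1+h(s)\bigr)
\]
for all $s\in S(\Qbar)$ and all $x\in X_s(\Qbar)$ that lie in an algebraic
subgroup of $G_s$ of dimension at most~$t$, and on no $t$-anomalous
subvariety of~$X_s$.
\end{theorem}

We follow Habegger's plan, as did K\"uhne and Ge: place the subgroups in a
compact space of real subgroups, obtain positivity from an Ax--Schanuel
theorem, and convert it into a height estimate by Siu's criterion. The
difficulty in a nonsplit family is that the toric part of the height is not
semipositive, and its curvature involves the moving extension class. We
treat the extension class as an extra abelian coordinate. The negative
curvature can then be absorbed by a small multiple of an ample class
together with a large multiple of a class that vanishes on the subgroup. The
key point, in Proposition~\ref{prop:onepair}, is that the constant in Siu's
criterion stays bounded below as the first multiple tends to zero.

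Our method does not reach the inadmissible subgroups, which occur where
$A_s$ has extra endomorphisms. Proposition~\ref{prop:zp} shows that the
Zilber--Pink conjecture removes this restriction from
Corollary~\ref{cor:bhc}. All other results are unconditional.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A numerical criterion for height estimates}
\label{section:siu}

As in~\cite{Hab1,Sil11}, the starting point is Siu's theorem.

\begin{theorem}
\label{thm:siu}
\textup{(Siu, \cite[Theorem~2.2.15]{Laz})}
If $D$ and $E$ are nef $\QQ$-divisors on a projective variety of
dimension~$n$ and $(D^n)>n(D^{n-1}\cdot E)$, then $D-E$ is big.
\end{theorem}

In this section $X$ is a smooth irreducible closed subvariety of an affine
space over~$\Qbar$, of dimension $n\ge1$. Put
$dd^c=\frac{i}{\pi}\partial\bar\partial$ and
\[
  h_X(x)=h\bigl([1,x]\bigr),\qquad
  \f_X(x)=\tfrac12\log\bigl(1+\|x\|^2\bigr).
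\]
For a smooth plurisubharmonic function $\f$ on $X(\CC)$, let
\[
  m_j(\f)=\int_{X(\CC)}(dd^c\f)^j\wedge(dd^c\f_X)^{n-j}.
\]

\begin{definition}
A \emph{model pair} is a pair $\bigl(c\,h([f]),\,c\log\|f\|\bigr)$, where
$c>0$ is rational and $f$ is a tuple of regular functions on~$X$ with no
common zero. A pair $(\ell,\f)$, with $\ell:X(\Qbar)\to\RR$ and $\f$ smooth
and plurisubharmonic, is \emph{good} if for every $\e>0$ there is a model
pair $(\ell',\f')$ with
\begin{equation}
  \label{eqn:good}
  |\ell-\ell'|\le\e h_X+O(1),\qquad |\f-\f'|\le\e\f_X+O(1).
\end{equation}
The bounded terms may depend on~$\e$.
\end{definition}

Taking tensor products of tuples shows that a sum of good pairs is good. The
next result is a variant of the height inequalities and mass formulas
of~\cite{DGH,GV,YZ}. We include the short proof.

\begin{proposition}
\label{prop:criterion}
If $(\ell,\f)$ is good, then every $m_j(\f)$ is finite. If moreover
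$\kappa>0$ satisfies $m_n(\f)>n\kappa\,m_{n-1}(\f)$, then
$\ell\ge\kappa h_X-O(1)$ on a nonempty Zariski open subset of~$X$.
\end{proposition}
\begin{proof}
Suppose first that $\f_1$ and $\f_2$ are smooth and plurisubharmonic, and
that $\chi=\f_2-\f_1$ tends to $+\infty$ at infinity. The integrands of
$m_j(\f_2)$ and $m_j(\f_1)$ differ by $dd^c\chi\wedge R$ with $R$ closed and
positive. For a regular value $c$ of~$\chi$, Stokes' theorem gives
\[
  \int_{\chi\le c}dd^c\chi\wedge R=\int_{\chi=c}d^c\chi\wedge R\ge0.
\]
Letting $c\to\infty$ shows that $m_j(\f_1)\le m_j(\f_2)$.

Now take $(\ell',\f')$ as in~\eqref{eqn:good}, given by $c$ and~$f$. On the
closure of the graph of $[f]$ in a product of two projective spaces,
consider the nef classes $D=c\,\Ocal(0,1)$ and $E=\Ocal(1,0)$. Then
$m_j(\f')=(D^j\cdot E^{n-j})$. By the first paragraph,
\[
  m_j(\f)\le m_j(\f'+2\e\f_X),\qquad m_j(\f')\le m_j(\f+2\e\f_X).
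\]
The first inequality shows that $m_j(\f)$ is finite. The second shows that
the $m_j(\f')$ stay bounded as $\e\to0$, and then the two together give
$m_j(\f')\to m_j(\f)$.

Choose a rational $\kappa'>\kappa$ with $m_n(\f)>n\kappa'm_{n-1}(\f)$. For
small~$\e$, Theorem~\ref{thm:siu} says that $D-\kappa'E$ is big. A multiple
of it is effective, so $\ell'\ge\kappa'h_X-O(1)$ on a nonempty open set.
It remains to take $\e\le\kappa'-\kappa$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Canonical heights on semiabelian schemes}
\label{section:heights}

Let $\Pcal$ be the Poincar\'e bundle on $A\times_SA^\vee$. By the
Weil--Barsotti formula, there are sections $q_1,\dots,q_r\in A^\vee(S)$ such
that a point $x\in G_s$ above $p\in A_s$ is a tuple of nonzero vectors $x_j$
in the lines $\Pcal_{(p,q_j(s))}$. Put
\[
  J=A\times_S(A^\vee)^r,\qquad
  \iota:G\to J,\quad \iota(x)=\bigl(p,q_1(s),\dots,q_r(s)\bigr).
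\]
Let $L_j$ be the pull-back of $\Pcal$ to~$J$ by the coordinates $(p,q_j)$,
so that $x_j$ is a vector in $L_j$ above~$\iota(x)$. The reason for
introducing $J$ is that $L_j$ is symmetric on~$J$, although it is
antisymmetric as a bundle in the variable~$p$ alone.

Let $\Ncal$ be the group of symmetric rigidified line bundles on~$J$,
written additively and tensored with~$\RR$. This is a finite dimensional
vector space. For $w\in\RR^r$ we put $L_w=\sum w_jL_j\in\Ncal$.

A rigidified line bundle has a canonical metric $\|\cdot\|_v$ at each
place~$v$. These metrics respect tensor products, pull-backs by
homomorphisms, and rigidified isomorphisms~\cite[\S9.5]{BG}. The
N\'eron--Tate height of a point is $\hhat_N=-\sum_v\log\|\sigma\|_v$, where
$\sigma$ is any nonzero vector of $N$ above it. Here and below, sums over
places carry the usual weights. We extend $\hhat_N$ linearly to $N\in\Ncal$
and pull it back to~$G$. We also put
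\[
  \lambda_{w,v}(x)=\sum_jw_j\log\|x_j\|_v,\qquad
  \hhat_w(x)=\sum_v\bigl|\lambda_{w,v}(x)\bigr|.
\]
The group law of $G_s$ is given by an isometry, so $\lambda_{w,v}$ is a
homomorphism on~$G_s$. We write $\lambda_w$ for this function on $G(\CC)$.

Fix a symmetric relatively ample rigidified bundle $\Theta_0$ on~$A$, and
use it as the polarization. The \emph{canonical height} of $x\in G_s(\Qbar)$
is
\[
  \hhat(x)=\hhat_{\Theta_0}(p)+\sum_j\sum_v\bigl|\log\|x_j\|_v\bigr|.
\]

The polarization identifies $A^\vee$ with $A$ up to isogeny. Each
$N\in\Ncal$ then has a quadratic form on $\Lie J_s=(\Lie A_s)^{r+1}$, and
inequalities between elements of $\Ncal$ refer to these forms. In terms of
the Euclidean inner product of~$\Theta_0$, we have
\[
  L_w(p,q)=2\langle p,q_w\rangle,\qquad\text{where } q_w=\sum w_jq_j.
\]
We let $\Theta\in\Ncal$ be the ample class $|p|^2+\sum|q_j|^2$. The same
formulas compute $\hhat_N$ if the inner product is read as the N\'eron--Tate
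pairing on $A_s(\Qbar)\otimes\RR$.

The curvature $\omega_N$ of the canonical metric is the Betti form of~$N$;
see \cite[\S2]{DGH} and \cite[\S6.2]{YZ}. Recall that the Betti coordinates
of a point are the real coordinates of its logarithm in a locally constant
basis of $H_1(J_s,\RR)=\Lie J_s$. Up to a positive constant,
$\omega_N(\xi,i\xi)$ is the value of the quadratic form $N$ on the
derivative of the Betti coordinates along the tangent vector~$\xi$. In
particular, $N\ge0$ implies $\omega_N\ge0$. We pull these forms back to~$G$,
where $dd^c\lambda_w=-\omega_{L_w}$.

Now let $X\subset G$ be a smooth irreducible affine subvariety. Choose line
bundles $N_i$ that form a basis of~$\Ncal$, and shrink $X$ so that each
$\iota^*N_i$ has a nowhere vanishing section $\sigma_i$ on~$X$. For
$N=\sum a_iN_i$ put $\f_N=-\sum a_i\log\|\sigma_i\|$, so that
$dd^c\f_N=\omega_N$. Finally, let
\[
  \rho(y)=\log\bigl(\exp(y)+\exp(-y)\bigr),
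\]
which satisfies $\rho(y)=|y|+O(1)$, $|\rho'|<1$ and $\rho''>0$.

\begin{lemma}
\label{lemma:good}
\textup{(a)} There is a constant $C$ such that, on $X(\Qbar)$,
\[
  |\hhat_N|\le C\|N\|(h_X+1),\qquad \hhat_w\le C\|w\|(h_X+1).
\]
\textup{(b)} Let $N\in\Ncal$ and $w_1,\dots,w_k\in\RR^r$ satisfy
$N\pm L_{w_1}\pm\dots\pm L_{w_k}\ge0$ for all choices of signs. Then
\[
  \ell=\hhat_N+\sum_i\hhat_{w_i},\qquad
  \f=\f_N+\sum_i\rho(\lambda_{w_i})
\]
form a good pair, and
\begin{equation}
  \label{eqn:gamma}
  dd^c\f\ge\gamma,\qquad\text{where }
  \gamma=\sum_i\rho''(\lambda_{w_i})\,d\lambda_{w_i}\wedge d^c\lambda_{w_i}\ge0.
\end{equation}
\end{lemma}
\begin{proof}
We have
$dd^c\f=\gamma+\omega_N-\sum\rho'(\lambda_{w_i})\omega_{L_{w_i}}$. At each
point, the part after $\gamma$ is a convex combination of the semipositive
forms $\omega_{N\pm L_{w_1}\pm\cdots}$. This gives~\eqref{eqn:gamma}.

We next recall the local form of the Silverman--Tate
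estimate~\cite{Sil83}. Suppose that finitely many sections $\theta_l$
generate a symmetric rigidified bundle $L$ on $J\times_SX$, and put
$U_v=\log\max_l\|\theta_l\|_v$. Then on the fiber above $x\in X$,
\begin{equation}
  \label{eqn:tate}
  |U_v|\le C\log^+\|x\|_v+c_v,
\end{equation}
where $c_v$ depends only on the place of $\QQ$ below~$v$ and is zero for
almost all places. Indeed, $4U_v-U_v\circ[2]$ compares the two generating
systems $(\theta_l^4)$ and $([2]^*\theta_l)$ of~$4L$. Since $J\times_SX$ is
proper over~$X$, each member of one system satisfies a monic homogeneous
equation over the other, with coefficients in $\Qbar[X]$. So
$4U_v-U_v\circ[2]$ obeys a bound of the shape~\eqref{eqn:tate}. As $U_v$ is
bounded on each fiber, Tate's telescoping sum gives~\eqref{eqn:tate}.

Assume now that $N$ and the $w_i$ are rational, and that $N-L_m$ is ample
for each of the vectors $m=\pm w_1\pm\dots\pm w_k$. To
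prove~\eqref{eqn:good} we may multiply the data by a positive integer. So we
may suppose that $w_i\in\ZZ^r$, that $N=\sum a_iN_i$ with $a_i\in\ZZ$, and
that each $N-L_m$ is generated on $J\times_SX$ by sections~$\theta_{m,l}$.
Write $x^m=\bigotimes x_j^{m_j}$ and $\sigma=\bigotimes\sigma_i^{a_i}$. For
an integer $\nu\ge1$, symmetry makes $[\nu]^*\theta_{m,l}$ a section of
$\nu^2(N-L_m)$. Hence
\[
  f_{m,l}(x)=\frac{x^{\nu^2m}\otimes\bigl([\nu]^*\theta_{m,l}\bigr)(\iota x)}
  {\sigma(x)^{\nu^2}}
\]
are regular functions on $X$ with no common zero. Since
$\max_m\lambda_{m,v}=\sum_i|\lambda_{w_i,v}|$, the estimate~\eqref{eqn:tate}
gives
\[
  \Bigl|\frac1{\nu^2}\log\max_{m,l}|f_{m,l}|_v
  -\sum_i|\lambda_{w_i,v}|+\log\|\sigma\|_v\Bigr|
  \le\frac{C\log^+\|x\|_v+c_v}{\nu^2}.
\]
For large~$\nu$, summing over $v$ yields the first half
of~\eqref{eqn:good}, and our complex place yields the second half.

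A model pair is $O(h_X+1)$ in its first entry and $O(\f_X+1)$ in its second.
Apply the case just treated with $k=0$, and then with $k=1$ and $w_1$ a
standard basis vector. Since ample rational classes span~$\Ncal$, we obtain
(a) together with
\[
  |\f_N|\le C\|N\|(\f_X+1),\qquad |\lambda_w|\le C\|w\|(\f_X+1).
\]
General data as in (b) are limits of rational ample data: add a small
multiple of $\Theta$ to $N$ and perturb. By these four bounds,
property~\eqref{eqn:good} passes to the limit.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Real subgroups and anomalous subvarieties}
\label{section:real}

Let $\Kcal$ be the set of pairs $(e,w)$ of the following kind. The element
$e\in\End(A/S)\otimes\RR$ is an idempotent fixed by the Rosati involution,
of complex rank~$g_1$ say, the tuple $w=(w_1,\dots,w_k)$ is orthonormal
in~$\RR^r$, and
\[
  g_1+r-k\le t.
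\]
The set $\Kcal$ is compact. To $(e,w)\in\Kcal$ we attach the class
$N=N_{e,w}\ge0$ given by
\[
  N(p,q)=\bigl|(1-e)p\bigr|^2+\sum_{i=1}^k|eq_{w_i}|^2,
\]
and the height
\[
  \ell_{e,w}=\hhat_N+\sum_{i=1}^k\hhat_{w_i}+h\circ\psi.
\]
We can write
$L_{w_i}(p,q)=2\langle(1-e)p,q_{w_i}\rangle+2\langle p,eq_{w_i}\rangle$. By
the Cauchy--Schwarz inequality, $|L_{w_i}|\le2\sqrt{N\Theta}$ as functions
of $(p,q)$. Therefore
\begin{equation}
  \label{eqn:absorb}
  \eta\Theta+r^2\eta^{-1}N\pm L_{w_1}\pm\dots\pm L_{w_k}\ge0
  \qquad\text{for all $\eta>0$.}
\end{equation}

\begin{lemma}
\label{lemma:subgroup}
Let $H\subset G_s$ be admissible of dimension at most~$t$. There is a pair
$(e,w)\in\Kcal$ such that
\[
  \ell_{e,w}(x)\le(r+1)\hhat(x-y)+h\bigl(\psi(x)\bigr)
  \qquad\text{for all $x\in X_s(\Qbar)$, $y\in H(\Qbar)$.}
\]
\end{lemma}
\begin{proof}
Let $H^0$ be the identity component, let $B_s$ be its image in~$A_s$, and
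let $e\in\End(A/S)\otimes\QQ$ be the orthogonal projector onto the abelian
subscheme~$B$. Let $\Lambda\subset\ZZ^r$ be the group of characters that are
trivial on $H^0\cap\GG_m^r$, and let $w$ be an orthonormal basis of
$\Lambda\otimes\RR$. Then $g_1+r-k=\dim H$.

For $m\in\Lambda$, the map $x\mapsto x^m$ on $H^0$ factors through~$B_s$. It
gives a nowhere vanishing section over $B_s$ of the line bundle~$q_m(s)$.
Thus $q_m(s)$ is trivial on~$B_s$, which means that $eq_m(s)=0$. Also the
homomorphism $\lambda_{m,v}$ is bounded on~$H^0$, because $B_s$ is
projective, so it vanishes on~$H$. Hence $\hhat_{w_i}(x)=\hhat_{w_i}(x-y)$
and $\hhat_N(x)=|(1-e)p'|^2$, where $p'$ is the image of $x-y$ in~$A_s$.
Each of these $k+1$ numbers is at most $\hhat(x-y)$.
\end{proof}

To obtain positivity we use the mixed Ax--Schanuel theorem. Consider an
admissible graded-polarized variation of integral mixed Hodge structures on
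a smooth irreducible complex variety~$Y$. Its local period map $\Phi$ takes
values in an algebraic variety $\check D$ of filtrations. The image lies in
a single orbit $O\subset\check D$ of the complex points of the connected
algebraic monodromy group, and the weak Mumford--Tate domain of $Y$ is open
in~$O$.

\begin{theorem}
\label{thm:as}
\textup{(Chiu~\cite{Chiu}, Gao--Klingler~\cite[Theorem~1.1]{GK})}
If $Z$ is an irreducible analytic germ that is Zariski dense in~$Y$, then
the Zariski closure in $Y\times\check D$ of the graph of $\Phi|_Z$ has
dimension at least $\dim Z+\dim O$.
\end{theorem}

\begin{lemma}
\label{lemma:defect}
Let $Z\subset G(\CC)$ be an irreducible analytic germ with Zariski
closure~$Y$. Then $\delta(Y)-\dim Y\le\delta(Z)-\dim Z$.
\end{lemma}
\begin{proof}
Moving to a nearby point of~$Z$, we may replace $Y$ by its smooth locus. The
homology $V$ of the $1$-motive $[\ZZ\to G_s]$, $1\mapsto x$, is an
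admissible variation on~$Y$~\cite[\S4]{Andre}. Its Hodge filtration is the
kernel of $V_\CC\to\Lie G_s$, so $(\tau,z,\zeta,u)$ are affine coordinates
for its period map. The filtration on $V$ induces filtrations on
\[
  \operatorname{gr}^W_{-1}V,\qquad V/W_{-2}V,\qquad
  (V/W_{-2}V)\oplus W_{-1}V.
\]
These have coordinates $\tau$, $(\tau,z)$ and $(\tau,z,\zeta)$,
respectively. Passing to them commutes with monodromy, so we get a tower of
orbits
\[
  O=O_4\to O_3\to O_2\to O_1\to O_0=\text{point}.
\]
All fibers of $O_i\to O_{i-1}$ have the same dimension~$o_i$. Hence
$d_i(Y)\le o_i$ and $d_i(Z)\le o_i$. Theorem~\ref{thm:as} gives
$\dim Y+\sum d_i(Z)\ge\dim Z+\sum o_i$. Therefore
\[
  \delta(Y)-\delta(Z)\le\sum_{i=2,4}\bigl(o_i-d_i(Z)\bigr)
  \le\sum_{i=1}^4\bigl(o_i-d_i(Z)\bigr)\le\dim Y-\dim Z.\qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:positive}
Suppose that $X^\circ$ contains a smooth point $x_0$ of~$X$. Let
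$(e,w)\in\Kcal$, let $\gamma$ be as in~\eqref{eqn:gamma}, and put
$\alpha=\omega_N+\psi^*\omega_{\mathrm{FS}}$, where $\omega_{\mathrm{FS}}$
is the Fubini--Study form. Then $\alpha+\gamma$ is positive definite on a
nonempty Euclidean open subset of the smooth locus of $X(\CC)$.
\end{proposition}
\begin{proof}
The images of $e$ and $1-e$ in $H_1(A_s,\RR)$ are locally constant, complex
and mutually orthogonal. Near~$x_0$, choose the symplectic basis
in~\eqref{eqn:periods} to respect this decomposition. Then $\tau$ is block
diagonal with blocks $\tau_1,\tau_2$, and $z=(z_1,z_2)$ with
$z_1\in\CC^{g_1}$.

The $j$th row of $\zeta$ is, up to sign, a logarithm of~$q_j$. Write
$w_i^T\zeta=(\zeta_{i1},\zeta_{i2})$ and $u_i=w_i\cdot u$. Define real
vectors $b,b',c_i,c_i'$ and complex numbers $\mu_i$ by
\begin{equation}
  \label{eqn:leaf}
  z_2=\tau_2b+b',\qquad
  \zeta_{i1}=\tau_1c_i+c_i',\qquad
  u_i=c_i\cdot z_1+b\cdot\zeta_{i2}+\mu_i,
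\end{equation}
where the dot product is bilinear. These give a real analytic map
\[
  \beta=\bigl(b,b',(c_i,c_i',\mu_i)_i,\psi\bigr)
\]
on a neighborhood of $x_0$ in $X(\CC)$.

We claim that the kernel of $\alpha+\gamma$ lies in the kernel of~$d\beta$.
The vectors $(b,b')$ and $(c_i,c_i')$ are, up to sign, the Betti coordinates
of $(1-e)p$ and~$eq_{w_i}$. So their differentials vanish on the complex
subspace $\ker\alpha$, as does~$d\psi$. By~\eqref{eqn:leaf}, $d\mu_i$ is
then complex linear on $\ker\alpha$. Next, $\lambda_{w_i}$ lifts to the real
linear form on $\Lie G_s$ that kills the periods and equals $-2\pi\Im u_i$
on the torus. Thus
\[
  \lambda_{w_i}
  =-2\pi\bigl(\Im u_i-\Im(w_i^T\zeta)\,(\Im\tau)^{-1}\Im z\bigr)
  =-2\pi\Im\mu_i.
\]
If $\xi$ lies in the kernels of both $\alpha$ and~$\gamma$, then
$d\lambda_{w_i}$ kills $\xi$ and~$i\xi$, so $d\mu_i(\xi)=0$. This proves the
claim.

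The fibers of $\beta$ are complex analytic, since they are cut out by
equations $\psi=\text{constant}$ and by~\eqref{eqn:leaf} with fixed
coefficients. Suppose that the fiber through $x_0$ contains an irreducible
germ $Z\ni x_0$ of positive dimension. On~$Z$, the entries of $z_2$ lie
in~$F_1$ and the $u_i$ lie in~$F_3$, so $\delta(Z)\le g_1+r-k\le t$. Let $Y$
be the Zariski closure of $Z$ in~$X$. Then $\psi$ is constant on~$Y$, and
Lemma~\ref{lemma:defect} gives
\[
  \dim Y\ge\delta(Y)-t+\dim Z>\delta(Y)-t.
\]
This contradicts $x_0\in X^\circ$, so $x_0$ is isolated in its fiber.

The equations of the fibers depend holomorphically on their coefficients. By
semicontinuity of fiber dimension, every point near $x_0$ is isolated in its
fiber. The constant rank theorem now shows that $d\beta$ is injective on the
open set where its rank is maximal.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
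\section{Proof of Theorem~\ref{thm:main}}
\label{section:proof}

We begin with a single real subgroup. Assume that $X$ is irreducible of
dimension $n\ge1$ and that $X^\circ$ contains a smooth point. Replace $X$ by
a smooth affine open subset as in Section~\ref{section:heights}, on which
$\psi$ is given by a tuple $f$ of regular functions with no common zero. Put
$\f_\psi=\log\|f\|$. The conclusion of Proposition~\ref{prop:positive}
remains true after this shrinking.

\begin{proposition}
\label{prop:onepair}
For each $(e,w)\in\Kcal$ there is a $\kappa>0$ such that
$\ell_{e,w}\ge\kappa h_X-O(1)$ on a nonempty Zariski open subset of~$X$.
\end{proposition}
\begin{proof}
Let $a$ be the maximal rank of $\alpha$ on $X(\CC)$, so that
$\alpha^{a+1}=0$. The form $\alpha$ is real analytic, so it has rank $a$ on
a dense open set. By Proposition~\ref{prop:positive}, there is a point of
this set at which $\gamma$ is positive definite on $\ker\alpha$. Hence
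\[
  I=\int_{X(\CC)}\alpha^a\wedge\gamma^{n-a}>0.
\]

For $0<\eta\le1$, put $N_\eta=\eta\Theta+r^2\eta^{-1}N$ and
\begin{align*}
  \ell_\eta&=\hhat_{N_\eta}+\sum_i\hhat_{w_i}
     +\eta^{-1}\bigl(\hhat_N+h\circ\psi\bigr),\\
  \f_\eta&=\f_{N_\eta}+\sum_i\rho(\lambda_{w_i})
     +\eta^{-1}\bigl(\f_N+\f_\psi\bigr).
\end{align*}
By~\eqref{eqn:absorb} and Lemma~\ref{lemma:good}, this is a good pair. The
form $T_\eta=dd^c\f_\eta$ satisfies
\[
  \gamma+\eta^{-1}\alpha\le T_\eta\le T_1+(r^2+1)\eta^{-1}\alpha.
\]
The lower bound is~\eqref{eqn:gamma}. The upper bound holds because
\[
  T_\eta-T_1=(\eta-1)\omega_\Theta+(\eta^{-1}-1)(r^2\omega_N+\alpha)
\]
and $0\le\omega_N\le\alpha$.

The lower bound gives $m_n(\f_\eta)\ge I\eta^{-a}$. For $m_{n-1}$, expand
the $(n-1)$st power of the upper bound. Only the powers $\alpha^j$ with
$j\le a$ survive, and $\alpha\le T_1$. Therefore
\[
  m_{n-1}(\f_\eta)\le(r^2+2)^{n-1}m_{n-1}(\f_1)\,\eta^{-a},
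\]
where $m_{n-1}(\f_1)$ is finite by Proposition~\ref{prop:criterion}. The two
estimates involve the same power of~$\eta$. So there is a $\kappa_0>0$,
\emph{independent of~$\eta$}, with
$m_n(\f_\eta)>n\kappa_0m_{n-1}(\f_\eta)$. For each~$\eta$,
Proposition~\ref{prop:criterion} then gives
\[
  \ell_\eta\ge\kappa_0h_X-O(1)
\]
on a nonempty open set. On the other hand,
\[
  \ell_\eta\le\eta\hhat_\Theta+(r^2+1)\eta^{-1}\ell_{e,w}.
\]
By Lemma~\ref{lemma:good}(a) we can fix $\eta$ so small that
$\eta\hhat_\Theta\le\frac12\kappa_0(h_X+1)$. The proposition follows with
$\kappa=\eta\kappa_0/(2r^2+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
Keep the assumptions made at the start of this section. We have
$|\hhat_{w_i}-\hhat_{w_i'}|\le\hhat_{w_i-w_i'}$, and $N_{e,w}$ depends
continuously on~$(e,w)$. So Lemma~\ref{lemma:good}(a) gives
\[
  |\ell_{e',w'}-\ell_{e,w}|\le\tfrac12\kappa(h_X+1)
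\]
for all $(e',w')$ in a neighborhood of~$(e,w)$, where $\kappa$ is the
constant of Proposition~\ref{prop:onepair}. Throughout this neighborhood,
$\ell_{e',w'}\ge\frac12\kappa h_X-O(1)$ with a single open set and a single
constant.

Finitely many such neighborhoods cover~$\Kcal$. Hence there are a nonempty
Zariski open set $U\subset X$ and constants $c>0$ and $c'$ such that
\[
  \ell_{e,w}(x)\ge c\,h_X(x)-c'
  \qquad\text{for all $x\in U(\Qbar)$ and all $(e,w)\in\Kcal$.}
\]
Since $h=O(h_X+1)$, Lemma~\ref{lemma:subgroup} gives~\eqref{eqn:main}
on~$U$. This proves the second assertion of the theorem.

The first assertion follows by induction on $\dim X$, the case of dimension
zero being trivial. For a subvariety $X'\subset X$ we have
$X^\circ\cap X'\subset(X')^\circ$, so we may assume that $X$ is irreducible.
If $X^\circ$ contains a smooth point, we use the estimate on~$U$ and apply
the induction hypothesis to the complement of~$U$. Otherwise we apply it to
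the singular locus.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniformity, Ribet sections, and exceptional fibers}
\label{section:uniform}

\begin{proof}[Proof of Theorem~$\ref{thm:uniform}$]
Every subgroup is admissible because $A$ is constant. Apply
Theorem~\ref{thm:main} with $y=x$, taking for $\psi$ the projection
$X\to S$ followed by a projective embedding of~$S$.
\end{proof}

The next example shows why $\delta$ is defined by periods and not by
subgroups. It is a Ribet section in the sense of~\cite{BE}.

\begin{example}
\label{ex:ribet}
Let $E$ be the Legendre family of elliptic curves, and let $S$ be its fibered
square, with coordinates $(y_1,y_2)$. Let $A$ be the pull-back of $E^2$
to~$S$, and let $G$ be its extension by $\GG_m$ with class $q=(y_1,y_2)$.
Above $p=(y_2,-y_1)$, the line
\[
  \Pcal_{(p,q)}=\Pcal_{(y_2,y_1)}\otimes\Pcal_{(y_1,y_2)}^{-1}
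\]
has a canonical generator of norm one at every place. This defines a section
$X\subset G$ with $\dim X=\dim G_s=3$.

The subgroups and quotients of $G$ reveal nothing unusual. The section
generates a Zariski dense subgroup of the generic fiber, and it dominates
the threefold~$E^2$. However, it is torsion wherever $y_1$ and $y_2$ are
torsion, by Kronecker's theorem. These points fill a Zariski dense union of
curves, so the torsion points have unbounded height on every nonempty open
subset of~$X$.

The periods do detect this. For suitable branches we have
$\Im\zeta\,(\Im\tau)^{-1}\Im z=0$ on~$X$. The generator has norm one, so
$\Im u=0$ and $u$ is constant. Thus $\delta(X)\le2$, and $X$ is
$0$-anomalous.
\end{example}

The Zilber--Pink conjecture~\cite{Pink} predicts the following. If $M$ is
the smallest special subvariety of a mixed Shimura variety that contains an
irreducible subvariety~$X$, then the special subvarieties of $M$ of
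codimension greater than $\dim X$ meet $X$ in a set that is not Zariski
dense.

\begin{proposition}
\label{prop:zp}
Assume the Zilber--Pink conjecture for mixed Shimura varieties. Then
Corollary~$\ref{cor:bhc}$ holds for all algebraic subgroups of the fibers of
dimension at most~$t$, admissible or not.
\end{proposition}
\begin{proof}
We use induction on $\dim X$. We may assume that $X$ is irreducible, of
positive dimension, and not itself $t$-anomalous, so
$\dim X\le\delta(X)-t$. Replace $S$ by a smooth open subset of the image
of~$X$, and then by a finite \'etale cover with a level structure. All
endomorphisms of the geometric generic fiber of $A$ are then defined
over~$S$. By Corollary~\ref{cor:bhc} and induction, it suffices to show that
the points $x\in X$ lying in an inadmissible subgroup $H$ of dimension at
most $t$ are not Zariski dense.

Map $X$ to the mixed Shimura variety that classifies the data
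$(A_s,q_1,\dots,q_r,x)$, and let $M$ be the special closure of the image.
The periods of a special subvariety fill an open subset of an orbit. As in
Lemma~\ref{lemma:defect}, its dimension is therefore the sum of its four
numbers~$d_i$, and these can only decrease on subvarieties.

Let $M'\subset M$ be a component through the image of $x$ of the locus along
which $H$ deforms as a subgroup containing the marked point. This is a Hodge
locus, so $M'$ is special. The fiber $A_s$ has an extra endomorphism, so
$d_1(M')<d_1(M)$. Equations of the form~\eqref{eqn:leaf} hold on $M'$ with
constant coefficients, so $\delta(M')\le t$. Hence
\[
  \dim M-\dim M'\ge1+\delta(M)-t\ge1+\delta(X)-t>\dim X,
\]
and the conjecture applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Specialization of sections}
\label{section:specialization}

Silverman's theorem~\cite{Sil83} treats abelian schemes over a curve. Ge's
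theorem~\cite[Theorem~A]{Ge} allows bases of dimension up to that of the
simple factors of~$A$. A linear relation among sections of $G$ imposes $g+r$
conditions, so for semiabelian schemes the natural range is
$\dim S\le g+r$. In larger dimension, the locus where a relation holds has
no isolated points.

\begin{corollary}
\label{cor:spec}
Let $P_1,\dots,P_l\in G(S)$ have images $p_1,\dots,p_l\in A(S)$. Assume that
$g\ge1$, that $\dim S\le g+r$, and that:
\begin{enumerate}
\item[\textup{(a)}] every simple factor of the geometric generic fiber of
$A$ has a generically finite moduli map;
\item[\textup{(b)}] the section $(p_1,\dots,p_l,q_1,\dots,q_r)$ generates a
Zariski dense subgroup of the generic fiber of $A^l\times(A^\vee)^r$.
\end{enumerate}
Then for some nonempty Zariski open $U\subset S$, the height is bounded on
\[
  \bigl\{s\in U(\Qbar):
  \text{$P_1(s),\dots,P_l(s)$ are linearly dependent over $\ZZ$}\bigr\}.
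\]
\end{corollary}
\begin{proof}
Let $X\cong S$ be the image of $(P_1,\dots,P_l)$ in~$G^l$. A nontrivial
relation puts the corresponding point of $X$ in an admissible subgroup of
dimension $t=(l-1)(g+r)$. Let $s_0\in S(\CC)$ lie over the generic point
of~$S$. We will show that $\delta(Y)=l(g+r)$ for every irreducible
$Y\subset X_\CC$ of positive dimension through~$s_0$. Since $\dim Y\le g+r$,
no such $Y$ is $t$-anomalous. The second assertion of
Theorem~\ref{thm:main}, with $\psi$ constant, then gives the result.

The fiber at $s_0$ is a base change of the geometric generic fiber. So (b)
continues to hold over~$Y$, and every isogeny factor of $A$ over a cover of
$Y$ comes from a factor over a cover of~$S$. By (a), no nonzero factor is
isotrivial over~$Y$. In this situation, Andr\'e's
theorem~\cite[Theorem~3]{Andre} describes the part of the algebraic
monodromy group of $Y$ that acts trivially on $H_1(A_s)$: it translates the
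logarithms of the $p_i$ and $q_j$ by arbitrary and independent periods.

The Zariski closure of the image of the period map of $Y$ is stable under
the algebraic monodromy group. The translations of the logarithms of the
$p_i$ therefore give $d_2(Y)=lg$. Now take an element that translates only
the logarithm of~$p_i$, by a period~$\xi$, and one that translates only the
logarithm of~$q_j$, by a period~$\xi'$. Their commutator translates the
$j$th toric coordinate of the logarithm of $P_i$ by the intersection number
$\pm(\xi\cdot\xi')$, and fixes all other coordinates. Since $g\ge1$, this
number can be made nonzero. So the Zariski closure is stable under all
translations of~$u$, and $d_4(Y)=lr$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
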